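\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{slem}[thm]{Sublemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\up}{\uparrow}
\newcommand{\Dac}{\Delta^{\rm ac}}

\begin{document}

\title[Polyhedral approximation in dimension three]
{A three-dimensional space with curvature bounded above and no polyhedral approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a three-dimensional, locally compact, geodesically complete $\CAT(-1)$-space which is not a Gromov-Hausdorff limit of three-dimensional polyhedral $\CAT(\kappa)$-spaces for any $\kappa$. The space consists of four smooth half-spaces glued along a plane, and the obstruction is carried by a finite subset.
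\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a finite-dimensional $\CAT(\kappa)$-space. This paper deals with the question whether $X$ is a limit of polyhedral $\CAT(\kappa)$-spaces of its own dimension. By a {\it polyhedral space} we mean a complete length space with a locally finite triangulation whose simplices are isometric to simplices of a model space of constant curvature $k$, where $k$ depends only on the space.

For surfaces the answer is affirmative. It belongs to the classical theory of Alexandrov-Zalgaller \cite{AZ} and Reshetnyak \cite{Re}, where polyhedral approximation is the main tool; see \cite{CHRT} for a recent account. For branching spaces, Burago-Buyalo \cite{BB} and Nagano-Shioya-Yamaguchi \cite{NSY} proved that every two-dimensional, locally compact, geodesically complete space of curvature $\le\kappa$ is a limit of two-dimensional polyhedra with piecewise smooth metrics of curvature $\le\kappa$.

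In higher dimensions, the closest work is that of Petrunin \cite{Pe} on Lipschitz approximations of Riemannian manifolds. He formulated a necessary condition, namely that the {\it cosectional curvature} be at most $\kappa$, and obtained partial converses. This condition is stronger than the sectional curvature bound in dimensions $\ge4$. In dimension three, however, the two bounds are equivalent. Moreover, a compact manifold of any dimension satisfies the condition once $\kappa$ is increased. Thus the question remained open in dimension three, and as far as we know, no obstruction was known in any dimension if one may relax the curvature bound.

We show that the answer is negative in dimension three, even with a relaxed bound. The distance between two points is written as $|p,q|$.

\begin{thm}\label{thm:main}
There are a three-dimensional, locally compact, geodesically complete $\CAT(-1)$-space $X$ and a point $o\in X$ with the following property. For every $\kappa\in\R$ and every neighborhood $U$ of $o$, there exist a finite set $F\subset U$ and $\delta>0$ such that no map $\iota$ from $F$ to a polyhedral $\CAT(\kappa)$-space of dimension $\le3$ satisfies
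\[
 \bigl|\,|\iota(p),\iota(q)|-|p,q|\,\bigr|<\delta\qquad\text{for all } p,q\in F.
\]
\end{thm}

The following is immediate.

\begin{cor}\label{cor:GH}
For no $\kappa\in\R$ is $X$ a pointed Gromov-Hausdorff limit of polyhedral $\CAT(\kappa)$-spaces of dimension $\le3$.
\end{cor}

\begin{rem}
The approximating spaces need not be geodesically complete or homeomorphic to $X$. A uniform $\CAT$-condition is needed, since every compact length space is a limit of graphs. For $\kappa\le0$, the Cartan-Hadamard theorem shows that Corollary \ref{cor:GH} also covers locally $\CAT(\kappa)$-spaces homotopy equivalent to $X$.
\end{rem}

\begin{rem}
In \cite{BB} and \cite{NSY}, the word ``polyhedral'' refers only to the topology. Our $X$ is piecewise smooth, so it is the constant curvature of the simplices that matters here. We do not decide whether $X$ is a limit of polyhedral spaces of higher dimension, nor whether there is an example which is a topological three-manifold.
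\end{rem}

Let us outline the proof. The space $X$ has four pages along a surface, and the sum of the second fundamental forms of any two pages has rank one at $o$. Suppose that a polyhedral space $Z$ is close to $X$. We take a strainer map $f$ from $Z$ to $\R^2$ in the directions of the surface (cf.\ \cite{BGP}, \cite{LN}), and minimize weighted sums of squared distance functions on the fibers of $f$. The minimum points form a barycentric simplex of the kind introduced by Kleiner \cite{Kl}. The minimum values give three convex functions on a disk, one for each splitting of the pages into two pairs. Since $\dim Z\le3$, the largest of the three values is always attained twice. This is the four-point condition for tree metrics \cite{Bu}, also known as the tropical Pl\"ucker relation \cite{SS}. The three functions are close to $|x|^2/2$, and they almost split with respect to three different orthonormal frames. Since $Z$ is polyhedral, the pointwise Hessian of their maximum is small on most of the disk. We prove that these properties are incompatible.

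Section \ref{sec:basic} collects basic facts. In Section \ref{sec:space}, we construct $X$ and expand its distance functions near $o$. Section \ref{sec:plane} contains the theorem on convex functions in the plane. In Section \ref{sec:approx}, we derive such functions from polyhedral approximations and prove Theorem \ref{thm:main}.

\section{Basic properties of $\CAT(\kappa)$-spaces and convex functions}\label{sec:basic}

Our references are \cite{BH}, \cite{AKP} for $\CAT(\kappa)$-spaces and ultralimits, and \cite{EG}, \cite{Gu} for convex functions. We write $d_u$ for the distance function from $u$, $B(o,r)$ for a closed ball, $\Sigma_x$ for the space of directions, and $\up_x^y\in\Sigma_x$ for the direction to $y$.

Let $B$ be a closed ball of radius $10$ in a complete $\CAT(K)$-space with $K>0$ small. Then $B$ is convex. For $u\in B$, the function $d_u$ is convex on $B$, and $d_u^2/2$ has second derivative $\ge1-CK$ along geodesics in $B$, with an absolute constant $C$. If $Y\subset B$ is closed and convex, the nearest point projection $B\to Y$ does not increase the distance to any point of $Y$. Hence a positive combination of functions $d_u^2$ and $d_w$ with $u,w\in Y$ attains its minimum over $B$ in $Y$.

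We use the following case of the gluing theorem of Kosovski\u\i. If a Riemannian metric is written as $dt^2+h_t$ near the boundary, where $t\ge0$ is the distance to the boundary, we call $\frac12\pa_th_t|_{t=0}$ the second fundamental form.

\begin{thm}[\cite{Ko}]\label{thm:glue}
Let finitely many Riemannian manifolds of the same dimension be glued along their isometric boundaries $\Gamma$. Suppose that the sectional curvatures of the manifolds and of $\Gamma$ are $\le\kappa$, and that the sum of the second fundamental forms of any two of the manifolds is positive semidefinite. Then the resulting length space has curvature $\le\kappa$.
\end{thm}

An open simplex of a polyhedral space is called a {\it cell}. At a point $z$ of a cell $\sigma$, the space $\Sigma_z$ is the join of the unit sphere of $\sigma$ and the link of $\sigma$. By the first variation formula, $d_u|_\sigma$ is therefore differentiable at $z$ whenever $u\ne z$ lie in a ball $B$ as above.

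\begin{lem}\label{lem:unfold}
Let $Z$ be a three-dimensional polyhedral $\CAT(K)$-space, $K>0$, with simplices of curvature $k$. Let $u$ lie in a $3$-cell and $z$ in a cell $\sigma$, where $|u,z|<\pi/\sqrt K$. Suppose that the geodesic from $u$ to $z$ misses the $1$-skeleton. Then a neighborhood of $z$ in $\sigma$ embeds isometrically in the model space $M^3_k$ so that $d_u$ becomes the distance from a point.
\end{lem}

\begin{proof}
Off the $1$-skeleton, a point of a closed $3$-simplex has a neighborhood which is a ball or a union of half-balls glued along a disk. The geodesic starts in a $3$-cell. So it meets $2$-cells transversally, finitely many times, and passes from one half-ball to another as a straight line in their union. Develop the $3$-simplices along the geodesic into $M_k^3$. The geodesic becomes a segment $\tilde u\tilde z$. For $z'\in\sigma$ near $z$, the segment $\tilde u\tilde z'$ crosses the same faces. It defines a local geodesic of length $<\pi/\sqrt K$ from $u$ to $z'$, which is minimizing.
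\end{proof}

The next lemma needs only upper bounds on angles.

\begin{lem}\label{lem:strainer}
Let $B$ be as above, let $Y\subset B$ be convex, and let $w_1^\pm,w_2^\pm\in B\setminus Y$. Suppose that $\angle w_1^\pm\,y\,w_2^\pm\le\pi/2+\delta$ for all $y\in Y$ and all four choices of signs. Then the map $f:Y\to\R^2$ with components $f_m=(d_{w_m^-}-d_{w_m^+})/2$ is $(1+\delta)$-Lipschitz.
\end{lem}

\begin{proof}
Let a geodesic in $Y$ make angles $\theta_m^\pm$ with the directions to $w_m^\pm$ at some point. Its right derivatives are $f_m'=(\cos\theta_m^+-\cos\theta_m^-)/2$. Exchanging $w_m^+$ and $w_m^-$ if necessary, we assume $f_m'\ge0$. Put $\theta_m=\min\{\theta_m^+,\pi/2\}$. From $\theta_1^-\le\theta_2^++\pi/2+\delta$ we get $-\cos\theta_1^-\le\sin\theta_2+\delta$, and similarly with the indices exchanged. Thus
\[
 0\le 2f_1'\le\cos\theta_1+\sin\theta_2+\delta,\qquad
 0\le 2f_2'\le\sin\theta_1+\cos\theta_2+\delta .
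\]
The right-hand sides form the sum of two unit vectors and $(\delta,\delta)$. Hence $|f'|\le1+\delta$.
\end{proof}

The following is a form of the classical developability of convex functions with vanishing Monge-Amp\`ere measure.

\begin{lem}\label{lem:develop}
Let $V$ be a differentiable concave function on a convex open set $\Omega\subset\R^3$ with $\mathcal H^2(\nabla V(\Omega))=0$. Let $T$ be the set where $V$ agrees with one fixed tangent affine function. If a plane $\Pi$ supports $T$ at a point $y\in T$, then $\Pi\cap\Omega\subset T$.
\end{lem}

\begin{proof}
We may assume $V\le0$ and $T=\{V=0\}$, which is convex and closed in $\Omega$. Suppose $y''\in(\Pi\cap\Omega)\setminus T$, and let $y'$ be the last point of $T$ on the segment $yy''$. Take a plane $P\ne\Pi$ containing this segment. Then $y'$ is an extreme point of $T\cap P$. Let $D\subset P\cap\Omega$ be a closed disk around $y'$. Since $y'$ is not in the convex hull of $T\cap\pa D$, there is an affine function $l$ on $P$ with $l(y')>0$ and $l<0$ on $T\cap\pa D$. For small $s>0$, the function $V+sl$ is positive at $y'$ and negative on $\pa D$. The same holds for all affine functions close to $sl$. Taking maximum points, we see that the gradient image of $V|_P$ has an interior point. But this set is a projection of a subset of $\nabla V(\Omega)$, a contradiction.
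\end{proof}

\section{Construction of the space}\label{sec:space}

From now on, $\{a,b,c\}=\{1,2,3\}$. Fix three orthonormal frames of $\R^2$:
\begin{equation}\label{eq:frames}
\begin{gathered}
 \xi_a=(\cos\theta_a,\sin\theta_a),\qquad \eta_a=(-\sin\theta_a,\cos\theta_a),\\
 (\theta_1,\theta_2,\theta_3)=(-\pi/12,\ \pi/12,\ 0).
\end{gathered}
\end{equation}
Define symmetric matrices by $A_0=\frac12(\sum_a\xi_a\otimes\xi_a-I)$ and $A_a=\xi_a\otimes\xi_a-A_0$. Then
\begin{equation}\label{eq:A}
 A_0+A_a=\xi_a\otimes\xi_a,\qquad A_b+A_c=\eta_a\otimes\eta_a .
\end{equation}

Let $(\Gamma,g_\Gamma)$ be the hyperbolic plane of curvature $-4$, with normal coordinates $x\in\R^2$ at a point $o$. Let $\chi\ge0$ be a smooth function with compact support on $[0,\infty)\times\Gamma$, equal to $1$ near $(0,o)$. For $0\le i\le3$, let the {\it page} $M_i$ be $[0,\infty)\times\Gamma$ with the metric
\[
 dt^2+\cosh^2(2t)\,g_\Gamma+2\beta t\chi(t,x)\langle A_i\,dx,dx\rangle .
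\]
For $\beta=0$ this is a half-space of curvature $-4$. We fix $\beta>0$ so small that the four metrics are positive definite and have sectional curvature $\le-1$. Let $X$ be the union of the pages glued along $\Gamma$.

\begin{lem}\label{lem:X}
$X$ is a locally compact, geodesically complete $\CAT(-1)$-space.
\end{lem}

\begin{proof}
The second fundamental forms are $\beta\chi A_i$. By \eqref{eq:A} and Theorem \ref{thm:glue}, $X$ has curvature $\le-1$. It is complete, locally compact and contractible, and hence $\CAT(-1)$. If a geodesic from $q$ to $q'$ did not extend beyond $q'$, then $X\setminus\{q'\}$ would contract to $q$ along geodesics. However, folding $X$ onto two suitable pages retracts $X\setminus\{q'\}$ onto a punctured $\R^3$.
\end{proof}

For small $\e>0$, multiply the distance of $X$ by $\beta/\e$ and rescale the coordinates accordingly. On $B(o,20)$ the metric of $M_i$ becomes
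\begin{equation}\label{eq:metric}
 dt^2+\langle h_i(t,x)\,dx,dx\rangle,\qquad
 h_i=I+2\e tA_i+O\bigl(\e^2(t^2+|x|^2)\bigr),
\end{equation}
which depends smoothly on $\e$. Let $u_i=(1,0)\in M_i$. For small $r>0$, let $w_m^\pm=(0,\pm\sqrt r\,e_m)\in\Gamma$, $m=1,2$, and set
\begin{equation}\label{eq:functions}
\begin{gathered}
 \rho_i=\tfrac12d_{u_i}^2,\qquad f_m=\tfrac12(d_{w_m^-}-d_{w_m^+}),\qquad f=(f_1,f_2),\\
 \psi=\tfrac12\sum_{m=1}^2(d_{w_m^-}+d_{w_m^+}-2\sqrt r).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:expand}
There are symmetric matrices $B_i=I+\e A_i+O(\e^2)$, independent of $r$, such that for $q=(t,x)\in M_j$ with $t,|x|\le100r$ we have
\begin{enumerate}
\item $\rho_i(q)=\frac12(1\mp t)^2+\frac12\langle B_ix,x\rangle+O(r^3)$, with the minus sign if and only if $i=j$;
\item $f(q)=x+O(r^{3/2})$ and $\psi(q)=O(r^{3/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Riemannian geodesics from $u_i$ to interior points of $M_i$ near $o$ stay in the interior of $M_i$, so they are geodesics of $X$. Thus $\rho_i$ is smooth on $M_i$ near $o$. On the $t$-axis it equals $(1-t)^2/2$ and its $x$-gradient vanishes. By the second variation formula, its $x$-Hessian at $o$ is given by
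\[
 \langle B_ix,x\rangle=\min\Bigl\{\int_0^1\langle h_i(t,0)\dot y,\dot y\rangle\,dt\ \Big|\ y(0)=x,\ y(1)=0\Bigr\}.
\]
Hence $B_i=(\int_0^1h_i(t,0)^{-1}dt)^{-1}=I+\e A_i+O(\e^2)$. This proves the case $j=i$.

Let $j\ne i$. At $(0,x)$, the direction to $u_i$ makes an angle $O(r)$ with the $t$-line of $M_i$, and so an angle $\pi-O(r)$ with the $t$-line of $M_j$. The convex function $d_{u_i}$ therefore has slope between $1-O(r^2)$ and $1$ along the latter. This gives $d_{u_i}(q)=d_{u_i}(0,x)+t+O(r^3)$.

(2) Let $w=w_m^\pm$, regarded also as a point of $\R^2$. Along the coordinate segment from $q$ to $w$, the metric is Euclidean up to a factor $1+O(r)$. So $|q,w|\le|x-w|+O(r^{3/2})$. Conversely, if $h$ is the maximum of $t$ on the geodesic from $q$ to $w$, then \eqref{eq:metric} gives
\[
 |q,w|^2\ge h^2+(1-Ch-Cr)|x-w|^2\ge|x-w|^2-C'r^2 .
\]
Thus $|q,w_m^\pm|=\sqrt r\mp x_m+O(r^{3/2})$, which implies (2).
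\end{proof}

\section{Triples of convex functions}\label{sec:plane}

Let $D_R\subset\R^2$ be the open disk of radius $R$ around the origin, and put $Q(x)=|x|^2/2$. We call a function {\it round} on a disk if it has the form $\alpha Q+l$ there, with $\alpha\ge0$ and $l$ affine. The second derivatives of a convex function $G$ are measures. We denote by $\Dac G$ the density of the absolutely continuous part of $\Delta G$. Almost everywhere, it is the trace of the pointwise Hessian given by Alexandrov's theorem.

For any two of the frames \eqref{eq:frames}, the mixed derivatives $\pa_{\xi_a}\pa_{\eta_a}G$ and $\pa_{\xi_b}\pa_{\eta_b}G$ determine the trace-free part of $\Hess G$. Hence, for a convex function on a disk,
\begin{equation}\label{eq:round}
 \pa_{\xi_a}\pa_{\eta_a}G=\pa_{\xi_b}\pa_{\eta_b}G=0\quad\Longrightarrow\quad G\text{ is round}.
\end{equation}

\begin{defn}
An {\it admissible triple} on a disk consists of convex functions $G_1,G_2,G_3$ such that at each point at least two of them are equal to $G:=\max_aG_a$. Its {\it defect} is the measure
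\[
 \mathfrak d=\sum_a|\pa_{\xi_a}\pa_{\eta_a}G_a|+\min\{1,\Dac G\}\,dx .
\]
The triple is {\it split} if $\pa_{\xi_a}\pa_{\eta_a}G_a=0$ for every $a$.
\end{defn}

This section is devoted to the following result.

\begin{thm}\label{thm:plane}
There is no sequence of admissible triples $(G_a^\nu)$ on $D_1$ such that $G^\nu\to Q$ uniformly and $\mathfrak d^\nu(D_1)\to0$.
\end{thm}

\subsection{Split triples}

Put $s_a=\langle x,\xi_a\rangle$ and $\bar s_a=\langle x,\eta_a\rangle$. A split triple on $D_R$ has the form $G_a=g_a(s_a)+\bar g_a(\bar s_a)$ with convex $g_a,\bar g_a$. A {\it crease} of $G_a$ is a line $\{s_a=s\}$ or $\{\bar s_a=s\}$, where $s$ is an atom of $g_a''$ or of $\bar g_a''$ respectively. The size of the atom is called the {\it mass} of the crease. We fix $\Lambda=200$.

\begin{lem}\label{lem:split}
There is $\gamma_0>0$ such that every split admissible triple on $D_\Lambda$ with $|G-Q|\le\gamma_0$ satisfies one of the following$:$
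\begin{enumerate}
\item $G$ is round on $D_1;$
\item for some $a$, there is a disk on which $G_a<G$ and $G=\alpha Q+l$ with $\alpha>0$ and $l$ affine.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (2) fails. On the open set $\{G_a<G\}$ we have $G=G_b=G_c$. So \eqref{eq:round} shows that
\begin{equation}\label{eq:affine}
 G\text{ is locally affine on }\{G_a<G\}\text{ for each }a.
\end{equation}

\smallskip\noindent
Step 1). {\it If no crease meets $D_1$, then $(1)$ holds.}

In this case each $G_a$ is $C^1$ on $D_1$. At a given point, those $G_a$ which attain the maximum have the same gradient. Otherwise, since there are at most three of them, some extreme point of the convex hull of their gradients belongs to only one of them, and that function alone attains the maximum at a nearby point. Thus $G$ is $C^1$, and $\nabla G=\nabla G_a$ on $\{G=G_a\}$.

By the coarea formula, the derivative of a continuous $BV$ function vanishes, as a measure, on the zero set of the function. Applying this to $\pa_{\eta_a}(G-G_a)$, we see that $\pa_{\xi_a}\pa_{\eta_a}G$ vanishes on $\{G=G_a\}$. Every point lies in two of these sets. Hence the trace-free part of $\Hess G$ is zero on $D_1$, and $G$ is round there.

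\smallskip
We now assume that some crease meets $D_1$, and derive a contradiction.

\smallskip\noindent
Step 2). {\it Let $\ell$ be a crease of $G_a$, and let $y\in\ell\cap D_\Lambda$. Then $G_b(y)=G_c(y)=G(y)$. If $y$ is on no crease of $G_b$ or $G_c$, then $G_b$ and $G_c$ are affine near $y$.}

If $G_b(y)<G(y)$, then $G_a=G$ is affine near $y$ by \eqref{eq:affine}, which is impossible on a crease. This proves the first assertion. The second follows from \eqref{eq:affine} when $G_a(y)<G(y)$. Suppose $G_a(y)=G(y)$. Since $G_a\le G=\max\{G_b,G_c\}$ and $G_a$ is not differentiable at $y$, we have $\nabla G_b(y)\ne\nabla G_c(y)$. The difference is normal to $\ell$, because $G_b=G_c$ on $\ell$. The subgradients of $G_b$ and $G_c$ are continuous at $y$, so $G_b>G_c$ on a small open half-disk centered at $y$ and bounded by $\ell$. By \eqref{eq:affine}, $G_b$ is affine on this half-disk. As $\ell$ is parallel to neither $\xi_b$ nor $\eta_b$, the images of the half-disk under $s_b$ and $\bar s_b$ are neighborhoods of $s_b(y)$ and $\bar s_b(y)$. Hence $G_b$ is affine near $y$. The other half-disk gives the same for $G_c$.

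\smallskip\noindent
Step 3). {\it The six measures $g_a'',\bar g_a''$ are purely atomic on $[-10,10]$. Each of them gives an interval $J\subset[-9,9]$ the mass $|J|+O(\sqrt{\gamma_0})$.}

Let a crease $\ell$ of $G_a$ meet $D_1$. The segment $\ell\cap\bar D_{\Lambda/3}$ is a diagonal of a rectangle $R$ with sides parallel to $\xi_b$ and $\eta_b$. It makes angles $\ge\pi/12$ with these sides, so $\bar D_{10}\subset R\subset D_\Lambda$. The function $\Phi=Q-G_b$ is a function of $s_b$ plus a function of $\bar s_b$. Thus for each $x\in R$ there are $x'\in R$ and $y,y'\in\ell\cap R$ with $\Phi(x)+\Phi(x')=\Phi(y)+\Phi(y')$. We have $\Phi\ge-\gamma_0$ everywhere, and $\Phi\le\gamma_0$ on $\ell$ by Step 2). Therefore $|\Phi|\le3\gamma_0$ on $R$, and convexity gives the estimate for $g_b''$ and $\bar g_b''$. By Step 2) again, $g_b$ and $\bar g_b$ are locally affine at all but countably many points of $[-10,10]$. So their second derivatives are purely atomic there.

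The same applies to $G_c$. For small $\gamma_0$ it follows that $G_b$ has a crease meeting $D_1$. Repeating the argument with this crease, we obtain the assertion for $G_a$.

\smallskip\noindent
Step 4). Let $\mathcal A$ be the set of creases $\{s_1=s\}$ with $|s|\le1$, and $\mathcal B$ the set of creases $\{\bar s_2=s\}$ with $|s|\le1$. By Step 3), each family has total mass $2+O(\sqrt{\gamma_0})$. Fix $\ell\in\mathcal A$ with mass $m(\ell)$, and let $\ell'\in\mathcal B$ cross it at $y$. Note that $|y|\le2$. We have $G_1=G_3$ on $\ell'$. Comparing the jumps of the derivatives along $\ell'$ at $y$, we get
\begin{equation}\label{eq:jump}
 m(\ell)\cos\frac\pi6\le g_3''(\{s_3(y)\})\cos\frac\pi{12}+\bar g_3''(\{\bar s_3(y)\})\sin\frac\pi{12}.
\end{equation}
As $\ell'$ varies, the points $y$ lie in a segment of $\ell$ of length $L=2/\cos(\pi/6)$. The functions $s_3$ and $\bar s_3$ map this segment injectively onto intervals of lengths $L\sin(\pi/12)$ and $L\cos(\pi/12)$. Summing \eqref{eq:jump} over $\mathcal B$ and using Step 3), we obtain
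\[
 \#\mathcal B\cdot m(\ell)\le\frac{L\sin(\pi/6)}{\cos(\pi/6)}+O(\sqrt{\gamma_0})=\frac43+O(\sqrt{\gamma_0}).
\]
Symmetrically, $\#\mathcal A\cdot m(\ell')\le4/3+O(\sqrt{\gamma_0})$ for $\ell'\in\mathcal B$. Thus both families are finite, and one of least cardinality has total mass at most $4/3+O(\sqrt{\gamma_0})$. This is a contradiction for small $\gamma_0$.
\end{proof}

\subsection{Choice of a scale}

By a {\it rescaling} of a triple we mean a triple of the form
\begin{equation}\label{eq:rescale}
 \tilde G_a(x)=\frac{(G_a-l)(x_0+sx)}{\alpha s^2},
\end{equation}
where $s,\alpha>0$, the point $x_0$ and the affine function $l$ do not depend on $a$. It is again admissible. The next lemma is proved by a stopping time argument of Calder\'on-Zygmund type.

\begin{lem}\label{lem:scale}
Let $(G_a^\nu)$ be admissible triples on $D_1$ with $G^\nu\to Q$ uniformly and $\mathfrak d^\nu(D_1)\to0$. Then a subsequence has rescalings on $D_\Lambda$ whose defects tend to zero and whose maxima converge locally uniformly to a function $G^\infty$ such that $|G^\infty-Q|\le\gamma_0$ and $G^\infty$ is not round on $D_1$.
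\end{lem}

\begin{proof}
We omit the index $\nu$. For a half-open square $S$ with center $x_0$ and side $s$, let $D(S)$ be the disk of radius $\Lambda s$ around $x_0$, and put $\alpha(S)=\Delta G(S)/(2|S|)$. Fix a small $\gamma\in(0,\gamma_0]$. We call $S$ {\it good} if $\alpha(S)>0$ and, for some affine $l$, the rescaling \eqref{eq:rescale} with $\alpha=\alpha(S)$ satisfies $|\tilde G-Q|\le\gamma$ on $D_\Lambda$.

Let $\mu$ be the Monge-Amp\`ere measure of $G$, that is, the area of the subgradient image. If $S$ is good, every $p\in[-0.49,0.49]^2$ is a subgradient of $\tilde G$ at a point within $2\sqrt\gamma$ of $p$. For small $\gamma$ this gives
\begin{equation}\label{eq:MA}
 \alpha(S)^2|S|\le1.1\,\mu(S).
\end{equation}

Let $S_0$ be a square of side $1/(2\Lambda)$ around the origin. Divide it into $(4\Lambda)^2$ equal squares, and repeat this indefinitely. Choose $\delta_\nu\to0$ with $\mathfrak d^\nu(D_1)/\delta_\nu\to0$, and consider the conditions
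\[
 \text{(i) $S$ is good};\qquad\text{(ii) }\tfrac12\le\alpha(S)\le2;\qquad\text{(iii) }\mathfrak d(D(S))\le\delta_\nu|S|.
\]
For large $\nu$ they hold for $S_0$. A maximal square violating one of them is called {\it stopped}. We claim that for large $\nu$ some stopped square is not good.

Suppose that all stopped squares are good. For any $N$, partition $S_0$ into the stopped squares of generation $\le N$ and the remaining squares of generation $N$. All of these are good, so \eqref{eq:MA} yields
\[
 \sum_S(\alpha(S)-1)^2|S|\le1.1\,\mu(S_0)-2\alpha(S_0)|S_0|+|S_0|=(0.1+o(1))|S_0|
\]
as $\nu\to\infty$, uniformly in $N$. Hence the stopped squares violating (ii) have total area at most $(0.4+o(1))|S_0|$. By the Vitali covering lemma, those violating (iii) have total area at most $C\mathfrak d(D_1)/\delta_\nu=o(1)$. So a set of positive measure in $S_0$ meets no stopped square. At almost every point of this set, Lebesgue differentiation gives $\Dac G\ge1$ from (ii), and $\min\{1,\Dac G\}\le\delta_\nu$ from (iii). This contradiction proves the claim.

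Let $S'$ be a stopped square which is not good. Its parent $S$ satisfies (i), (ii) and (iii). The rescaling associated with $S$ satisfies $|\tilde G-Q|\le\gamma$, and its defect on $D_\Lambda$ is at most $2\delta_\nu$. Passing to a subsequence, we may assume that $\tilde G$ converges locally uniformly to some $G^\infty$, and that the position of $S'$ in $S$ is fixed. In the new coordinates, the closure of $D(S')$ lies in $D_1$, because $1/\sqrt2+1/4<1$. If $G^\infty$ were round on $D_1$, its coefficient $\alpha$ would be close to $1$, and $S'$ would be good for large $\nu$. Thus $G^\infty$ is not round on $D_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Suppose that such a sequence exists, and apply Lemma \ref{lem:scale}. The rescaled functions $\tilde G_a^\nu$ are convex and uniformly bounded above. Along a subsequence, each of them converges locally uniformly on $D_\Lambda$, either to $-\infty$ or to a convex function $G_a^\infty$ with $\pa_{\xi_a}\pa_{\eta_a}G_a^\infty=0$. The maximum $G^\infty$ is still attained twice. If one limit were $-\infty$, the other two would equal $G^\infty$, which would be round by \eqref{eq:round}. So the limits form a split admissible triple, and Lemma \ref{lem:split}(2) holds for it.

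Restrict $(\tilde G_a^\nu)$ to a smaller concentric disk in the disk given there, and rescale by the fixed $\alpha$ and a fixed affine function. We obtain a new sequence satisfying the hypotheses of Lemma \ref{lem:scale}, now with $G_b^\nu=G_c^\nu=G^\nu$ for all large $\nu$. Apply that lemma once more. The mixed derivatives of the resulting limit vanish in the frames $b$ and $c$, so the limit is round by \eqref{eq:round}. This is a contradiction.
\end{proof}

\section{Approximations by polyhedral spaces}\label{sec:approx}

Suppose that the conclusion of Theorem \ref{thm:main} fails for our $X$, $o$ and some $U$, $\kappa$. Let $B_0\subset U$ be a small closed ball around $o$. Exhaust a dense subset of $B_0$ by finite sets, and fix a nonprincipal ultrafilter $\omega$. We obtain pointed polyhedral $\CAT(\kappa)$-spaces $Z_n$ of dimension $\le3$ whose ultralimit $Z_\omega$ contains $B_0$ isometrically, and hence as a convex subset. All limits in $n$ are taken along $\omega$.

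We may assume that the curvatures $k_n$ of the simplices are bounded. Indeed, $k_n\le\kappa$ unless $Z_n$ is a graph, in which case we put $k_n=\kappa$. By the link condition \cite[II.5.2]{BH}, $Z_n$ has curvature $\le k_n$. If $k_n\to-\infty$, convex balls of a fixed small radius in $Z_n$ would be $\CAT(k_n)$ by the Cartan-Hadamard theorem. Their limit would be a tree containing a neighborhood of $o$ in $X$, which is impossible.

For small $\e>0$, we multiply all distances by $\beta/\e$, as in Section \ref{sec:space}. Then $B_0$ has radius $>20$, each $Z_n$ is $\CAT(C\e^2)$, and $|k_n|\le C\e^2$. Here and below, the constants $C$ do not depend on $\e$, $r$ or $n$. We work in the balls $B=B(o,10)$ of these spaces, denoting the base points by $o$ as well.

\subsection{Barycenters}

We first choose good approximations of the points $u_i$.

\begin{lem}\label{lem:regular}
Let $u$ be one of the $u_i$. There are points $u^n\to u$ lying in $3$-cells of $Z_n$, and isometries $\Sigma_{u^n}Z_n\cong\Sigma_uX$, under which $\up_{u^n}^{y_n}\to\,\up_u^y$ whenever $y_n\to y\in(X\cap B)\setminus\{u\}$.
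\end{lem}

\begin{proof}
Let $v_0,\dots,v_3\in\Sigma_uX=S^2$ be the vertices of a regular tetrahedron, and put $q_j=\exp_u(sv_j)$ for a small $s>0$. Take $q_j^n\to q_j$. For a probability vector $\mu$, let $b(\mu)\in X$ and $b_n(\mu)\in Z_n$ be the minimum points in $B$ of $\sum\mu_jd_{q_j}^2$ and $\sum\mu_jd_{q_j^n}^2$. Set $\Phi=(d_{q_1},d_{q_2},d_{q_3})$, and define $\Phi_n$ similarly. The map $\Phi\circ b$ is a local diffeomorphism at $\mu^0=(\frac14,\dots,\frac14)$, and the continuous maps $\Phi_n\circ b_n$ converge to it uniformly. By a degree argument, the image under $\Phi_n\circ b_n$ of any given neighborhood of $\mu^0$ has interior points for $\omega$-almost all $n$. The Lipschitz map $\Phi_n$ sends the $2$-skeleton to a null set. Hence there are $\mu^n\to\mu^0$ such that $u^n=b_n(\mu^n)$ lies in a $3$-cell, and $u^n\to u$.

Identify $\Sigma_{u^n}$ with $S^2$, and put $\theta(y)=\lim\up_{u^n}^{y_n}$. By angle comparison, $\theta$ is well defined and does not increase comparison angles at $u$. It is constant along geodesics from $u$, so
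\[
 \langle\theta(y),\theta(y')\rangle\ge\langle\up_u^y,\up_u^{y'}\rangle .
\]
The first variation formula at $u^n$ gives $\sum_j\theta(q_j)=0=\sum_jv_j$. Taking $y'=q_j$ and summing over $j$, we find $\langle\theta(y),\theta(q_j)\rangle=\langle\up_u^y,v_j\rangle$ for all $y$ and $j$. In particular, after an orthogonal transformation we have $\theta(q_j)=v_j$, and then $\theta(y)=\,\up_u^y$.
\end{proof}

We denote these points of $Z_n$ again by $u_i$. Choose arbitrary points converging to $w_m^\pm$, and define $\rho_i$, $f$, $\psi$ on $Z_n$ by \eqref{eq:functions}. Let $\Theta_i(y)\in\R^2$ be the component of $\up_{u_i}^y$ orthogonal to $\pa_t$, written in an orthonormal basis which is $O(\e)$-close to the coordinate basis.

Consider the three-dimensional convex open set
\[
 \Omega=\Bigl\{\lambda=(\lambda_0,\dots,\lambda_3)\ \Big|\ \sum\lambda_i=1,\ \ 0<\lambda_i<\tfrac12+r\Bigr\}.
\]
For $\lambda\in\bar\Omega$ and $p\in\R^2$ with $|p|\le5r$, put
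\[
 H_\lambda=\sum_i\lambda_i\rho_i+10r\psi,\qquad L_{\lambda,p}=H_\lambda-\langle p,f\rangle .
\]
Up to an additive constant,
\begin{equation}\label{eq:L}
 L_{\lambda,p}=\sum_i\lambda_i\rho_i+\sum_{m,\pm}c_m^\pm d_{w_m^\pm},\qquad \tfrac52r\le c_m^\pm\le\tfrac{15}2r .
\end{equation}
Fix $C_0$ so that the second derivative of $\rho_i$ along geodesics in $B$ is at least $1-C_0\e^2$, and is at most $1+C_0\e^2$ along $\sigma$ near $z$ in the situation of Lemma \ref{lem:unfold}. Then $L_{\lambda,p}$ has a unique minimum point $z=z(\lambda,p)$ in $B$, and
\begin{equation}\label{eq:strong}
 L_{\lambda,p}(z')-L_{\lambda,p}(z)\ge\tfrac12(1-C_0\e^2)|z,z'|^2\qquad(z'\in B).
\end{equation}
In particular $z(\lambda,p)$ is continuous. Put $B_\lambda=\sum\lambda_iB_i$ and $t_\lambda=\max\{0,\,2\max_i\lambda_i-1\}$.

\begin{prop}\label{prop:Z}
Let $\e$ be small, and let $r$ be small enough depending on $\e$. For $\omega$-almost all $n$, the following hold in $Z_n$ for all $\lambda\in\bar\Omega$, $|p|\le5r$ and $z=z(\lambda,p):$
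\begin{enumerate}
\item $|o,z|<10r$, and $f$ is $(1+\e^2)$-Lipschitz on $B(o,10r);$
\item $|f(z)-p|\le C\e r$, and $\bigl|\min_i|u_i,z|-(1-t_\lambda)\bigr|\le\e r;$
\item if $t_\lambda=0$, then $|\Theta_i(z)-p|\le C\e r$ for every $i$, and
\[
 \bigl|L_{\lambda,p}(z)-\tfrac12+\tfrac12\langle B_\lambda^{-1}p,p\rangle\bigr|\le\e^2r^2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Consider $X$ first. By Lemma \ref{lem:expand}, at $(t,x)\in M_j$ with $t,|x|\le100r$ we have
\[
 L_{\lambda,p}=\tfrac12+\tfrac12t^2+(1-2\lambda_j)t+\tfrac12\langle B_\lambda x,x\rangle-\langle p,x\rangle+O(r^{5/2}).
\]
The main term is minimal at the point $(t_\lambda,B_\lambda^{-1}p)$ of a page with the largest weight, and it grows at least quadratically from there. Thus $L_{\lambda,p}$ has a local minimum within $O(r^{5/4})$ of that point, and by convexity this is $z(\lambda,p)$. By \eqref{eq:metric}, we also have $\Theta_i(0,x)=x+O(\e|x|+|x|^2)$. So for small $r$, the inequalities concerning $z$ hold in $X$ with room to spare, uniformly in $(\lambda,p)$.

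If $(\lambda^n,p^n)\to(\lambda,p)$, the points $z(\lambda^n,p^n)\in Z_n$ converge to the minimum point of $L_{\lambda,p}$ in $B\subset Z_\omega$. This point lies in the convex set $X\cap B$, as noted in Section \ref{sec:basic}. Hence the inequalities pass to $Z_n$ uniformly in $(\lambda,p)$, where Lemma \ref{lem:regular} is used for $\Theta_i$.

Finally, for $\omega$-almost all $n$ and $y\in B(o,10r)$, we have $|y,w_m^\pm|=\sqrt r+O(r)$ and $|w_1^\pm,w_2^\pm|\le\sqrt{2r}+O(r)$. By comparison, Lemma \ref{lem:strainer} applies with $\delta=O(\sqrt r)$.
\end{proof}

Let $\mathbf e_0,\dots,\mathbf e_3$ be the standard basis of $\R^4$. We shall use the weights
\[
 \lambda^{ij}=\frac{1-\e}2(\mathbf e_i+\mathbf e_j)+\frac\e5(2,1,1,1)\qquad(i\ne j).
\]
The three segments $J_a=[\lambda^{0a},\lambda^{bc}]$ have a common midpoint $\lambda^*$. They lie in the interior of the octahedron $\mathcal O=\{\sum\lambda_i=1,\ 0\le\lambda_i\le\frac12\}$, where $t_\lambda=0$. In the affine coordinates $y_a=\lambda_0+\lambda_a-\lambda_b-\lambda_c$, we have $\mathcal O=\{|y_1|+|y_2|+|y_3|\le1\}$, and $y_b=y_c=\e/5$ on $J_a$. Put $\Omega_i=\{\lambda\in\Omega\mid\lambda_i>\frac12+\frac r2\}$.

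\begin{slem}\label{slem:planes}
Let $r$ be small enough depending on $\e$. Suppose that planes $\Pi_a$ and $\Pi_b$ meet $J_a$ and $J_b$ respectively, and miss all $\Omega_i$. Then $\Pi_a\cap\Omega$ has points strictly on both sides of $\Pi_b$.
\end{slem}

\begin{proof}
It suffices to show that such planes $\Pi_a$ converge to $\{y_a=0\}$ as $r\to0$. Let $\Pi$ be a limit plane. It meets $J_a$, and hence the interior of $\mathcal O$. The convex sets $\Omega_i$ converge to the faces $F_i=\{\lambda_i=\frac12\}$ of $\mathcal O$, so each $F_i$ lies in a closed half-space bounded by $\Pi$. Any three of the $F_i$ together contain all vertices of $\mathcal O$. Therefore two of them lie on one side and two on the other. Then $\Pi$ contains the four vertices shared by the two pairs, so it is one of the three coordinate planes. Of these, only $\{y_a=0\}$ meets $J_a$.
\end{proof}

For each small $\e$, we now fix $r<\e$ and $Z=Z_n$ for which Proposition \ref{prop:Z} and Sublemma \ref{slem:planes} hold.

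\subsection{Convex functions on a disk}

Let $\lambda\in\Omega$ and $x\in D_{2r}$. By Proposition \ref{prop:Z}(2) and a degree argument, there is $p$ with $|p|\le3r$ and $f(z(\lambda,p))=x$. Then $z_\lambda(x):=z(\lambda,p)$ is the unique minimum point of $H_\lambda$ on the compact set $f^{-1}(x)\cap B$. The minimum value is
\begin{equation}\label{eq:V}
 V_\lambda(x):=H_\lambda(z_\lambda(x))=\max_{|p|\le5r}\bigl(\min_BL_{\lambda,p}+\langle p,x\rangle\bigr).
\end{equation}
Put $\zeta=(1-2C_0\e^2)/(1+\e^2)^2$ and $W_\lambda=V_\lambda-\frac12-\zeta Q$. For $z=z_\lambda(x)=z(\lambda,p)$ and $z'=z_\lambda(x')$, we have
\begin{equation}\label{eq:remainder}
\begin{split}
 W_\lambda(x')-W_\lambda(x)&-\langle p-\zeta x,x'-x\rangle\\
 &=L_{\lambda,p}(z')-L_{\lambda,p}(z)-\tfrac12\zeta|x'-x|^2,
\end{split}
\end{equation}
and by Proposition \ref{prop:Z}(1),
\begin{equation}\label{eq:zeta}
 \zeta|x'-x|^2\le(1-2C_0\e^2)|z,z'|^2 .
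\end{equation}
By \eqref{eq:strong}, the right-hand side of \eqref{eq:remainder} is nonnegative. Thus $W_\lambda$ is convex. It is in particular continuous, and \eqref{eq:strong} and \eqref{eq:remainder} show that $z_\lambda$ is continuous too.

We define convex functions on $D_2$ by
\[
 \varphi_{ij}(x)=\frac{2}{\e r^2}W_{\lambda^{ij}}(rx),\qquad
 G_a=\varphi_{0a}+\varphi_{bc},\qquad
 G(x)=\frac4{\e r^2}W_{\lambda^*}(rx).
\]
Since $H_{\lambda^{0a}}+H_{\lambda^{bc}}=2H_{\lambda^*}$, we have $G_a\le G$, and
\begin{equation}\label{eq:equality}
 G_a(x/r)=G(x/r)\iff z_{\lambda^{0a}}(x)=z_{\lambda^{bc}}(x)=z_{\lambda^*}(x).
\end{equation}
If $t_\lambda=0$, then \eqref{eq:V} and Proposition \ref{prop:Z}(3) give $|V_\lambda(x)-\frac12-\frac12\langle B_\lambda x,x\rangle|\le\e^2r^2$. Since $B_{\lambda^{ij}}=I+\frac\e2(A_i+A_j)+O(\e^2)$ and $B_{\lambda^*}=I+\frac\e4I+O(\e^2)$, it follows from \eqref{eq:A} that
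\begin{equation}\label{eq:limit}
 \varphi_{0a}\to\tfrac12s_a^2,\qquad\varphi_{bc}\to\tfrac12\bar s_a^2,\qquad G\to Q
\end{equation}
uniformly on $D_2$ as $\e\to0$. The Hessian measures are positive semidefinite and converge weakly. So their masses on $D_1$ are bounded, and
\begin{equation}\label{eq:kernel}
 \pa_{\eta_a}^2\varphi_{0a}(D_1)+\pa_{\xi_a}^2\varphi_{bc}(D_1)\to0 .
\end{equation}
By the Cauchy-Schwarz inequality, we conclude that
\begin{equation}\label{eq:mixed}
 |\pa_{\xi_a}\pa_{\eta_a}G_a|(D_1)\to0 .
\end{equation}

The next lemma is a consequence of the dimension bound.

\begin{lem}\label{lem:admissible}
$(G_1,G_2,G_3)$ is an admissible triple with maximum $G$.
\end{lem}

\begin{proof}
Since $\dim Z\le3$, the coarea formula shows that $f^{-1}(x)\cap B$ has finite $\mathcal H^1$-measure for almost every $x\in D_{2r}$. Fix such an $x$. The function $\lambda\mapsto V_\lambda(x)$ is a minimum of affine functions, attained at a unique point of a compact set. So it is concave and differentiable on $\Omega$, with differential $\sum\rho_i(z_\lambda(x))\,d\lambda_i$. Its gradient image is contained in a Lipschitz image of $f^{-1}(x)\cap B$, and is therefore $\mathcal H^2$-null. The set where it agrees with its tangent affine function at $\lambda^*$ is
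\[
 T=\{\lambda\in\Omega\mid z_\lambda(x)=z_{\lambda^*}(x)\}.
\]
On $\Omega_i$ we have $t_\lambda>r$. Hence $T$ misses every $\Omega_i$ by Proposition \ref{prop:Z}(2).

Suppose that neither $J_a$ nor $J_b$ is contained in $T$. Then each of them contains a boundary point of the convex set $T$. Let $\Pi_a$ and $\Pi_b$ be supporting planes of $T$ at these points. By Lemma \ref{lem:develop}, their intersections with $\Omega$ lie in $T$. By Sublemma \ref{slem:planes}, $T$ has points on both sides of $\Pi_b$, a contradiction. Thus $T$ contains at least two of the three segments. By \eqref{eq:equality}, at least two of the $G_a$ equal $G$ at $x/r$. By continuity, this holds at every point of $D_2$.
\end{proof}

It remains to use the constant curvature of the simplices. Let $E$ be the set of all $x\in D_{2r}$ such that the four geodesics from $z_{\lambda^*}(x)$ to the points $u_i$ miss the $1$-skeleton of $Z$. It is an open set.

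\begin{lem}\label{lem:E}
$|D_{2r}\setminus E|\le C\e r^2$.
\end{lem}

\begin{proof}
Let $P=\bar D_{3r}$ and $z(p)=z(\lambda^*,p)$. Adding the inequalities \eqref{eq:strong} for $p$ and $p'$, we get
\[
 (1-C_0\e^2)|z(p),z(p')|^2\le\langle p-p',f(z(p))-f(z(p'))\rangle .
\]
So $z(p)$ is $(1+C\e^2)$-Lipschitz. By Proposition \ref{prop:Z}(2), $|u_i,z(p)|\ge1-\e r$. Angle comparison at $u_i$ then shows that $\Theta_i\circ z$ is $(1+C\e)$-Lipschitz on $P$. By Proposition \ref{prop:Z}(3) and a degree argument, its image contains $D_{(3-C\e)r}$.

Let $N_i$ be the set of all $p\in P$ such that the geodesic from $u_i$ to $z(p)$ meets the $1$-skeleton. The map $\Theta_i$ is locally Lipschitz on $B\setminus\{u_i\}$ and constant along geodesics from $u_i$. So $\Theta_i(z(N_i))$ is a null set. It follows that $|P\setminus N_i|\ge(1-C\e)|P|$, that is, $|N_i|\le C\e r^2$. Since $D_{2r}\setminus E$ lies in the image of $\bigcup_iN_i$ under the $2$-Lipschitz map $f\circ z$, the lemma follows.
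\end{proof}

\begin{lem}\label{lem:flat}
Almost everywhere on $r^{-1}E$, we have
\[
 \Dac G\le6\sum_a\bigl(\pa_{\eta_a}^2\varphi_{0a}+\pa_{\xi_a}^2\varphi_{bc}\bigr),
\]
where the derivatives on the right are the pointwise ones.
\end{lem}

\begin{proof}
By Lemma \ref{lem:admissible}, $E$ is the union of the finitely many measurable sets
\[
 E(\sigma,a)=\{x\in E\mid z_{\lambda^*}(x)\in\sigma,\ G_a(x/r)=G(x/r)\},
\]
where $\sigma$ runs over the cells meeting $B$. Let $x\in E(\sigma,a)$ be a density point at which $W_\lambda$ is twice differentiable for the three weights $\lambda=\lambda^*,\lambda^{0a},\lambda^{bc}$. Take $x'\in E(\sigma,a)$ close to $x$. By \eqref{eq:equality}, the points $z=z_\lambda(x)$ and $z'=z_\lambda(x')$ are the same for the three weights, and they are close to each other in $\sigma$.

For a function $h$, let $\mathcal R(h)$ be the remainder at $z'$ of its first order Taylor expansion at $z$ along the segment $zz'$ in $\sigma$. Distance functions are convex, and differentiable along $\sigma$. So $\mathcal R(d_{w_m^\pm})\ge0$, and the differential of $L_{\lambda,p}|_\sigma$ vanishes at its minimum point $z=z(\lambda,p)$. By \eqref{eq:L}, the right-hand side of \eqref{eq:remainder} equals
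\begin{equation}\label{eq:two}
 \Bigl(\sum_i\lambda_i\mathcal R(\rho_i)-\tfrac12\zeta|x'-x|^2\Bigr)+\sum_{m,\pm}c_m^\pm\,\mathcal R(d_{w_m^\pm}).
\end{equation}
Since $x\in E$, Lemma \ref{lem:unfold} gives $|2\mathcal R(\rho_i)-|z,z'|^2|\le C_0\e^2|z,z'|^2$. Put $d=|z,z'|^2-\zeta|x'-x|^2$. By \eqref{eq:zeta}, $d\ge2C_0\e^2|z,z'|^2$. So the first term of \eqref{eq:two} lies between $d/4$ and $3d/4$ for each of the three weights. By \eqref{eq:L}, the second term also changes at most by a factor $3$ when the weight is changed.

Thus the first order Taylor remainder of $W_{\lambda^*}$ at $x'$ is at most three times that of $W_{\lambda^{0a}}$, and at most three times that of $W_{\lambda^{bc}}$. Since $x$ is a density point, the same inequalities hold for the Hessians at $x$. That is, $\Hess G\le6\Hess\varphi_{0a}$ and $\Hess G\le6\Hess\varphi_{bc}$ at $x/r$. Evaluating the first on $\eta_a$ and the second on $\xi_a$, we obtain the lemma.
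\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:X}, it suffices to derive a contradiction from the assumption made at the beginning of this section. Let $\e\to0$ along a sequence. By Lemma \ref{lem:admissible} and \eqref{eq:limit}, we have admissible triples on $D_1$ with $G\to Q$ uniformly. Lemmas \ref{lem:E} and \ref{lem:flat} together with \eqref{eq:kernel} give
\[
 \int_{D_1}\min\{1,\Dac G\}\,dx\le C\e+6\sum_a\bigl(\pa_{\eta_a}^2\varphi_{0a}(D_1)+\pa_{\xi_a}^2\varphi_{bc}(D_1)\bigr)\to0 .
\]
In view of \eqref{eq:mixed}, the defects on $D_1$ tend to zero. This contradicts Theorem \ref{thm:plane}.
\end{proof}

\end{document}
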